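\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator*{\esssup}{ess\,sup}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\begin{document}

\title{Decomposing quasiconformal mappings of the sphere}
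\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Background}

Let $n\geq2$, and for an invertible matrix $A$ put $H(A)=|A|\,|A^{-1}|$. A homeomorphism $f$ between Riemannian $n$-manifolds is \emph{quasiconformal} if it lies in $W^{1,n}_{loc}$, its derivative is invertible almost everywhere, and its \emph{dilatation}
\[
H(f)=\esssup_x H(Df(x))
\]
is finite. It is $K$-quasiconformal if $H(f)\leq K$. The other customary measures of distortion, analytic or metric, define the same class and tend to $1$ together with $H(f)$. We write $QC(S^n)$ for the group of orientation preserving quasiconformal homeomorphisms of the sphere. The following problem goes back to Gehring \cite{G3}. It is the quasiconformal half of Conjecture 1.1 of Fletcher and Markovic \cite{FM}.

\begin{conjecture}\label{conj}
For every $\epsilon>0$, each $f\in QC(S^n)$ is a composition of finitely many $(1+\epsilon)$-quasiconformal homeomorphisms of $S^n$.
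\end{conjecture}

For $n=2$ one joins the Beltrami coefficient of $f$ to zero and applies the measurable Riemann mapping theorem. For $n\geq3$ the Beltrami system is overdetermined, and the intermediate conformal structures need not come from mappings.

The known positive results concern more regular maps, or allow an exceptional set. Fletcher and Markovic \cite{FM} decomposed $C^1$ diffeomorphisms of $S^n$, and their factors are even close to isometries. Spirals and multitwists in the plane were factored by Freedman and He \cite{FH} and by Fletcher and Vellis \cite{FV}. David, Romney and Schul \cite{DRS} factored arbitrary bi-Lipschitz maps outside a set of small measure.

There is also evidence against the conjecture. He and Liu \cite{HL} showed that for $n\geq3$ one cannot require the dilatations of the factors to multiply to that of $f$. McMillan \cite{Mc} recently found, in each dimension $n\geq5$, quasiconformal homeomorphisms of closed manifolds that have no decomposition at all. He conjectured that a manifold whose transition maps decompose carries a PL structure. Every topological manifold of dimension $n\geq5$ has a quasiconformal atlas by Sullivan's theorem \cite{Su}, and not every such manifold is PL. His conjecture would therefore give indecomposable maps in Euclidean space.

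\subsection{Main results}

We prove Conjecture \ref{conj} in every dimension other than four, with a uniform bound for the number of factors.

\begin{theorem}\label{main}
Let $n\geq2$, $n\neq4$. For all $K\geq1$ and $\epsilon>0$ there is $m=m(n,K,\epsilon)$ such that every $K$-quasiconformal $f\in QC(S^n)$ is a composition of $m$ elements of $QC(S^n)$, each of which is $(1+\epsilon)$-quasiconformal.
\end{theorem}

As in \cite{FM}, the decomposition has a continuous version. Let $\chi$ be the spherical metric, and give $QC(S^n)$ the metric
\[
d_{QC}(g,h)=\log H(g\circ h^{-1})+\max_x\chi(g(x),h(x)).
\]

\begin{theorem}\label{path}
The space $(QC(S^n),d_{QC})$ is locally path connected for every $n\geq2$, and path connected for $n\neq4$.
\end{theorem}

On a closed manifold, the isotopy class is the only obstruction.

\begin{theorem}\label{mfd}
Let $M$ be a closed Riemannian manifold of dimension $n\geq2$, $n\neq4$. A quasiconformal homeomorphism of $M$ is isotopic to the identity if and only if, for every $\epsilon>0$, it is a composition of $(1+\epsilon)$-quasiconformal homeomorphisms of $M$ that move no point by more than $\epsilon$.
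\end{theorem}

\begin{remark}
A quasiconformal embedding of a domain of $\R^n$ in $\R^n$ agrees near each point with a quasiconformal homeomorphism of $S^n$ \cite{G1}. For $n\geq5$, the transition maps of a sufficiently fine Sullivan atlas on a closed manifold therefore decompose. Thus the conjecture of \cite{Mc} mentioned above is false.
\end{remark}

We do not settle Conjecture \ref{conj} for $n=4$, where the smoothing theory that we use is unavailable. By \cite{Mc}, that case would imply that every element of $QC(S^4)$ is a uniform limit of PL homeomorphisms, which appears to be unknown. We make no claim about the bi-Lipschitz half of the conjecture in \cite{FM}.

We first write $f$ as an infinite composition of maps of small dilatation whose supports become very sparse. This combines the Kirby--Siebenmann theory \cite{KS} with the cube by cube method of Tukia and V\"ais\"al\"a \cite{TV2} and with a stopping time argument of the kind used in \cite{Az,DRS}. We then show that on a sparse set the conformal structure induced by a map can be changed almost at will. This allows a fixed number of factors to be reused at every scale. The change is made by oscillations in the manner of Nash \cite{N}. It rests on a variant of Iwaniec's discovery that $H$ is not rank-one convex for $n\geq3$, see \cite{I,HM}.

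Section 2 contains the statements of three lemmas and the deduction of the theorems from them. The lemmas are proved in \S3.

\section{Outline of proof}

\subsection{Some notation}

Homeomorphisms of $\R^n$ preserve orientation, diffeomorphisms are $C^\infty$, and $gh$ means $g\circ h$. We write $\|g\|=\sup|g(x)-x|$ for the displacement of $g$, $|E|$ for Lebesgue measure, and $N(E,r)$ for the closed $r$-neighbourhood of $E$. A constant $C_n$ depends only on $n$. Constants $C$, and those implicit in $\simeq$, depend only on $n$ and $K$. Both may change from line to line. We fix a radial mollifier $\varphi\geq0$ supported in the unit ball and put $\varphi_t(x)=t^{-n}\varphi(x/t)$.

For a $K$-quasiconformal $f:\R^n\to\R^n$ let
\[
a(x,t)=t^{-1}\max_{|y-x|\leq t}|f(y)-f(x)|.
\]
We use the following standard facts \cite{V,G2}.
\begin{itemize}
\item[(Q1)] The $K$-quasiconformal maps fixing $0$ and $e_1$ form a normal family, with quasiconformal limits, and $H(\lim f_j)\leq\liminf H(f_j)^2$. The $1$-quasiconformal maps of $\R^n$ are similarities.
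\item[(Q2)] The map $f$ is quasisymmetric. In particular $a(x,t)\simeq a(y,s)$ if $s\simeq t$ and $|x-y|\leq Ct$. Moreover $\int_B|Df|^n\simeq|f(B)|\simeq(t\,a(x,t))^n$ for $B=B(x,t)$.
\item[(Q3)] If $E$ is a measurable subset of a ball or cube $B$, then each of $|E|/|B|$ and $|f(E)|/|f(B)|$ is at most $C$ times a positive power of the other. The exponent depends only on $n$ and $K$.
\end{itemize}

Let $X$ be the space of positive definite symmetric matrices of determinant one. Its metric is $d(\sigma,\tau)=(\sum\log^2\mu_i)^{1/2}$, where the $\mu_i$ are the eigenvalues of $\tau^{-1}\sigma$. Invertible matrices act isometrically by $A^*\sigma=|\det A|^{-2/n}A^T\sigma A$. Let $[\sigma,\tau]_t$, $0\leq t\leq1$, be the geodesic from $\sigma$ to $\tau$. Since $X$ is a Hadamard manifold,
\begin{equation}\label{convex}
d([\sigma,\tau]_t,[\sigma',\tau']_t)\leq(1-t)\,d(\sigma,\sigma')+t\,d(\tau,\tau').
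\end{equation}

A \emph{structure} is a measurable $X$-valued function, defined almost everywhere. Statements about structures are understood almost everywhere. For quasiconformal $g$ put $(g^*\sigma)(x)=Dg(x)^*\sigma(g(x))$ and $\sigma_g=g^*I$, so that $\sigma_{hg}=g^*\sigma_h$. The pseudometric $d(g,h)=\esssup d(\sigma_g,\sigma_h)$ satisfies
\begin{equation}\label{dH}
\log H(gh^{-1})\leq d(g,h)\leq\sqrt n\,\log H(gh^{-1}).
\end{equation}
An \emph{$\epsilon$-chain} is a finite sequence of quasiconformal homeomorphisms of $\R^n$ in which consecutive members have distance at most $\epsilon$.

\subsection{Smoothings}

A number $\lambda=\lambda(n)$, the reciprocal of a large integer, will be chosen in \S\ref{secsmooth}. For $j\geq0$ let $r_j=\lambda^j$, and let $\cD_j$ be the set of closed cubes of the lattice $r_j\Z^n$. These are the \emph{grid cubes}. A grid cube $Q$ has side $\ell(Q)$ and centre $x_Q$, and we put $\widehat Q=Q\times[\lambda\ell(Q),\ell(Q)]$. A family $\cB$ of grid cubes is \emph{Carleson} with constant $M$ if $\sum_{Q\in\cB,\,Q\subset Q_0}|Q|\leq M|Q_0|$ for every grid cube $Q_0$.

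\begin{definition}
A \emph{smoothing} of a $K$-quasiconformal $f:\R^n\to\R^n$ is a smooth map $F:\R^n\times(0,1]\to\R^n$ with the following properties.
\begin{itemize}
\item[(S1)] At each point $(x,t)$,
\[
|f^{-1}(F)-x|\leq Ct,\qquad|DF|+t|D^2F|\leq Ca(x,t),\qquad|(D_xF)^{-1}|\leq C/a(x,t).
\]
\item[(S2)] $D_xF(x,t)\to Df(x)$ as $t\to0$, for almost every $x$.
\item[(S3)] For each $\delta>0$ there is a Carleson family $\cB_\delta$, with constant depending only on $n,K,\delta$, such that
\[
|D_xF(x,s)-D_xF(x,t)|+t^{-1}|F(x,s)-F(x,t)|\leq\delta\,a(x,t)
\]
whenever $s<t$ and $\{x\}\times[s,t]$ meets no box $\widehat Q$ with $Q\in\cB_\delta$.
\end{itemize}
The smoothing is \emph{compact} if $F(x,t)=x$ whenever $t=1$ or $|x|$ is large, and each $\cB_\delta$ has bounded union. We put $R(F)=\sup d((D_xF)^*I,I)$, so that $R(F)\leq C$.
\end{definition}

\begin{lemma}\label{smooth}
Let $f:\R^n\to\R^n$ be $K$-quasiconformal.
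\begin{enumerate}
\item If $n\neq4$, then $f$ has a smoothing.
\item For any $n$, if $K$ is close enough to $1$, then $f$ has a smoothing $F$, and $R(F)\to0$ uniformly as $K\to1$.
\item If $n\neq4$ and $f$ is supported in the unit ball, then $f$ has a compact smoothing.
\end{enumerate}
\end{lemma}

\subsection{Sparse sets}

\begin{definition}
A \emph{gauge} is a bounded $\frac1{10}$-Lipschitz function $\rho:\R^n\to[0,\infty)$. Put $V_\rho=\{\rho>0\}$. A function $z$ on $V_\rho$ is \emph{$(L,\rho)$-slow} if it is locally Lipschitz and $|Dz|\leq L/\rho$. For $0<\eta<1$, an open set $U\subset V_\rho$ is \emph{$\eta$-sparse} for $\rho$ if
\[
|U\cap B(x,\rho(x))|\leq\eta\,|B(x,\rho(x))|\qquad\text{for all }x\in V_\rho.
\]
\end{definition}

A sparse set has its own gauge $\rho_U=\frac1{10}\dist(\cdot,\R^n\setminus U)$, and
\begin{equation}\label{small}
10\rho_U\leq\eta^{1/n}\rho.
\end{equation}
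The next lemma turns a smoothing into an infinite decomposition.

\begin{lemma}\label{chain}
Let $F$ be a smoothing of $f$, and let $\delta>0$ be small in terms of $n$ and $K$. There are gauges $1=\rho_0\geq\rho_1\geq\cdots$ and quasiconformal homeomorphisms $f_i$ of $\R^n$ such that $f_0=F(\cdot,1)$, $f_i=f$ outside $V_i=V_{\rho_i}$, and $f_i\to f$ locally uniformly. With $g_{i,l}=f_i^{-1}f_l$ for $l\geq i$, they have the following properties.
\begin{enumerate}
\item $d(f_i,\id)\leq R(F)+C\delta$, and $\sigma_{f_i}$ is $(C,\rho_i)$-slow.
\item If $\tau$ is $\sigma_{f_0}$ or $\sigma_{f_i}$, then $d(g_{i,l}^*\tau,g_{i,l+1}^*\tau)\leq C\delta$.
\item If $m\geq m_0(n,K,\delta,\eta)$ and $i\leq l\leq i+m$, then $U=g_{i,l}(V_{i+m})$ is $\eta$-sparse for $\rho_i$.
\item If $\sigma$ is a $(1,\rho_U)$-slow structure on this set $U$ and $d(\sigma,I)\leq R(F)+1$, then $g_{i,l}^*\sigma$ is $(C,\rho_{i+m})$-slow.
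\end{enumerate}
If $F$ is compact, then $\rho_0$ may be replaced by a gauge of compact support.
\end{lemma}

The main analytic step is the following. It is essential that the function $w$ does not depend on the two structures.

\begin{lemma}\label{reset}
Given $\epsilon,R,L>0$, there is $\eta>0$ with the following property. For every gauge $\rho$ and every set $U$ that is $\eta$-sparse for $\rho$, there is a measurable $w:V_\rho\to[0,1]$, equal to $1$ on $U$, for which the following holds. If $\sigma,\tau$ are $(L,\rho)$-slow structures within distance $R$ of $I$, then there is a bi-Lipschitz homeomorphism $\psi$ of $\R^n$, equal to the identity outside $V_\rho$, such that
\[
d(\psi^*\sigma,[\sigma,\tau]_w)\leq\epsilon\quad\text{on }V_\rho,
\]
and $\psi^*\sigma$ is $(1,\rho_U)$-slow on $U$.
\end{lemma}

\subsection{From infinite to finite decompositions}

\begin{proposition}\label{fold}
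Let $f:\R^n\to\R^n$ be $K$-quasiconformal and let $\epsilon>0$.
\begin{enumerate}
\item If $n\neq4$, there is an $\epsilon$-chain from $\id$ to $f$ whose length depends only on $n,K,\epsilon$.
\item For any $n$, if $K$ is close enough to $1$, there is an $\epsilon$-chain from $\id$ to $f$ that stays within distance $R_1(n,K)+\epsilon$ of $\id$. Here $R_1(n,K)\to0$ as $K\to1$.
\item If $n\neq4$ and $f$ has compact support, there is an $\epsilon$-chain of compactly supported maps from $\id$ to $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $\epsilon\leq1/2$, and it suffices to prove the statements with $C_n\epsilon$ in place of $\epsilon$. In (iii), rescale so that the support lies in the unit ball. Take $F$ from Lemma \ref{smooth}. Let $L$ be the constant $C$ of Lemma \ref{chain}, and apply that lemma with $L\delta\leq\epsilon$. Put $R=R(F)+\epsilon$. Let $\eta$ be given by Lemma \ref{reset} for $\epsilon$, $3R+\epsilon$ and $L$. Finally choose $m\geq m_0(n,K,\delta,\eta)$ with $2R/m\leq\epsilon$. Since $R\leq C$, we can take $\eta$ and $m$ to depend only on $n,K,\epsilon$.

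For each $j\geq0$ we construct maps $h_j^0,\dots,h_j^{3m}$ that join $f_0$ to $f_{jm}$. The first and last thirds of this chain are used in turn. While one of them receives the next $m$ factors of $f$, the other is cleared by Lemma \ref{reset}.

Put $W_j=V_{jm}$. For $0\leq k\leq3m$ define
\[
\tau_j^k=\begin{cases}\sigma_{f_0}&k\leq m,\\ [\sigma_{f_0},\sigma_{f_{jm}}]_{(k-m)/m}&m\leq k\leq2m,\\ \sigma_{f_{jm}}&k\geq2m.\end{cases}
\]
By \eqref{convex}, these structures are $(L,\rho_{jm})$-slow and lie within $R$ of $I$. Consecutive ones are at distance at most $\epsilon$. Let
\begin{align*}
S_j&=\{0,\dots,m\},& e_j(k)&=\min(k,m)&&\text{for even }j,\\
S_j&=\{2m,\dots,3m\},& e_j(k)&=\max(k-2m,0)&&\text{for odd }j.
\end{align*}
Writing $\sigma_j^k$ for the structure of $h_j^k$, we require:
\begin{itemize}
\item[(a)] $f_0,h_j^0,\dots,h_j^{3m},f_{jm}$ is a $5\epsilon$-chain, and $d(h_j^k,\id)\leq5R+2\epsilon$;
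\item[(b)] on $W_j$, each $\sigma_j^k$ is $(L,\rho_{jm})$-slow, $d(\sigma_j^k,I)\leq3R+\epsilon$ and $d(\sigma_j^k,\sigma_j^{k+1})\leq3\epsilon$;
\item[(c)] on $W_j$, we have $d(\sigma_j^k,\tau_j^k)\leq\epsilon$ for $k\in S_j\cup\{0,3m\}$.
\end{itemize}
For $j=0$ take $h_0^k=f_0$.

Suppose that stage $j$ is complete. Put $g^k=g_{jm,\,jm+e_j(k)}$ and $U^k=g^k(W_{j+1})$. Apply Lemma \ref{reset} to $\rho_{jm}$, $U^k$, $\sigma_j^k$ and $\tau_j^k$, using the same function $w$ for equal sets $U^k$. Call the resulting map $\psi^k$, and define
\[
h_{j+1}^k=h_j^k\,\psi^k\,g^k,\qquad\nu^k=(g^k)^*\tau_j^k.
\]
Both $\psi^k$ and $g^k$ are the identity outside $W_j$, and $d(g^k,\id)\leq2R$.

We have $d(\nu^k,\nu^{k+1})\leq\epsilon$ for all $k$. If $k,k+1\in S_j$, this is Lemma \ref{chain}(ii). Otherwise it holds because $g^k=g^{k+1}$. The definitions also give $\nu^k=\tau_{j+1}^k$ for $k\in S_{j+1}\cup\{0,3m\}$. Since $w=1$ on $U^k$,
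\[
d(\sigma_{j+1}^k,\nu^k)\leq\epsilon\quad\text{on }W_{j+1}.
\]
Together with Lemma \ref{chain}(iv), this proves (b) and (c) for $j+1$.

Outside $W_j$ no map in (a) has changed, so we need only check (a) on $W_j$. For $k\in S_j\cup\{0,3m\}$, property (c) shows that $(\psi^k)^*\sigma_j^k$ is within $2\epsilon$ of $\tau_j^k$. Hence $\sigma_{j+1}^k$ is within $2\epsilon$ of $\nu^k$. This bounds the two end links of the chain by $2\epsilon$, and the links with $k,k+1\in S_j$ by $5\epsilon$. For every other link, $g^k=g^{k+1}$ and the two functions $w$ coincide. By \eqref{convex} and (b), the length of such a link is at most $\epsilon+3\epsilon+\epsilon$. Finally, $(\psi^k)^*\sigma_j^k$ is within $3R+2\epsilon$ of $I$, which gives the second part of (a). The induction is complete.

Postcomposition with a similarity does not affect $d$. Normalize the $h_j^k$ to fix $0$ and $e_1$, and let $j\to\infty$ along a subsequence. By (Q1) and \eqref{dH}, we obtain a $C_n\epsilon$-chain from $f_0$ to $f$, with $3m+2$ links, that stays within $C_nR$ of the identity. In case (iii), $f_0=\id$ and all the $h_j^k$ are the identity outside the bounded set $V_0$. We can then pass to the limit without normalizing, which proves (iii).

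For (i) and (ii), apply the above to $x\mapsto f(Tx)$, and precompose the chain with $x\mapsto x/T$. The new chain ends at $f$, and its first member $\phi$ satisfies $|D^2\phi|\leq C|D\phi|/T$ by (S1). Normalize again and let $T\to\infty$. The first member subconverges to a linear map $A$ with $d(A,\id)\leq C_nR$. The geodesic from $I$ to $A^*I$ supplies a chain of linear maps from $\id$ to $A$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
After a rotation, $f$ fixes the point $\infty$ of $S^n=\R^n\cup\{\infty\}$. Let $h_0,\dots,h_m$ be the chain given by Proposition \ref{fold}(i) for $\log(1+\epsilon)$. By \eqref{dH}, the maps $h_kh_{k-1}^{-1}$ are $(1+\epsilon)$-quasiconformal, and their composition is $f$. The rotation can be absorbed in the last factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{path}]
The metric $d_{QC}$ is right invariant. It is complete, because a nonconstant uniform limit of $K$-quasiconformal maps is quasiconformal and satisfies the bound in (Q1). By (Q1), if $H(\phi)$ is close to $1$, then $M\phi$ is $d_{QC}$-close to $\id$ for some M\"obius map $M$.

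We claim that for each $\epsilon>0$ there is $\delta>0$ such that any $f$ with $d_{QC}(f,\id)<\delta$ is joined to $\id$ by arbitrarily fine $d_{QC}$-chains inside the $\epsilon$-ball about $\id$. Proposition \ref{fold}(ii) gives maps $\id=h_0,\dots,h_m=f$ with $H(h_{k+1}h_k^{-1})$ as close to $1$ as we wish, and with $H(h_k)$ close to $1$ in terms of $\delta$. After postcomposing the inner members with M\"obius maps, all the $h_k$ are $d_{QC}$-close to $\id$ in terms of $\delta$. Write $h_{k+1}=M_k\phi_kh_k$, with $M_k$ M\"obius and $\phi_k$ as close to $\id$ as we wish. Then $M_k$ is close to $\id$ in terms of $\delta$, so it is joined to $\id$ by a path $M_k^t$ of M\"obius maps of small diameter. Inserting enough maps $M_k^t\phi_kh_k$ proves the claim.

Let $\delta_i$ correspond to $2^{-i}\epsilon$, and suppose $d_{QC}(f,\id)<\delta_0$. Join $\id$ to $f$ by a chain with links shorter than $\delta_1$. Use the claim to replace each link by a chain with links shorter than $\delta_2$, and continue. By completeness these chains converge to a path from $\id$ to $f$ within distance $2\epsilon$ of $\id$. This proves local path connectedness. The orientation preserving M\"obius group is connected, so $h$ and $\phi h$ lie in the same path component whenever $H(\phi)$ is close to $1$. For $n\neq4$, Theorem \ref{main} now shows that there is only one component.
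\end{proof}

\begin{proof}[Proof of Theorem \ref{mfd}]
A homeomorphism of $M$ that is uniformly close to the identity is isotopic to it \cite{EK}. This gives one implication.

For the other, fix $\epsilon$ and let $G$ be the group of all compositions as in the statement. It contains every diffeomorphism that is smoothly isotopic to the identity. Let $f$ be quasiconformal and isotopic to the identity. By \cite[Corollary 1.3]{EK}, $f$ is a product of homeomorphisms supported in coordinate balls. By statement (T3) of \S\ref{secsmooth}, it is then a uniform limit of diffeomorphisms in $G$; compare \cite{Mul}. So we may assume that $f$ is uniformly close to the identity.

By Sullivan's quasiconformal version of the Edwards--Kirby deformation theorem, \cite{Su} and \cite[\S3]{TV1}, such an $f$ is a product of quasiconformal homeomorphisms supported in coordinate balls. Hence we may assume that $f$ has compact support in a chart $\R^n$, and that the metric of $M$ is Euclidean at the origin of this chart.

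Factor $f$ by Proposition \ref{fold}(iii) into compactly supported maps of Euclidean dilatation less than $1+\epsilon$. Conjugate the factors by $x\mapsto tx$. For small $t$ the new factors satisfy both bounds of the theorem in the metric of $M$, so $x\mapsto tf(x/t)$ belongs to $G$. On the support of $f$, the map $x\mapsto tx$ agrees with a diffeomorphism in $G$. Therefore $f\in G$.
\end{proof}

\section{Proofs of the Lemmas}

We prove the two analytic lemmas first and Lemma \ref{smooth} last. Both analytic lemmas use mollification at a variable scale.

\begin{lemma}\label{moll}
Let $\rho$ be a gauge, $0<\theta\leq1$, and let $v$ be an $M$-Lipschitz map on $\R^n$. There is a Lipschitz map $\tilde v$, equal to $v$ outside $V_\rho$ and smooth on $V_\rho$, with the following properties at each $x\in V_\rho$. The value $\tilde v(x)$ is an average of $v$ over $B(x,\theta\rho(x))$, the derivative $D\tilde v(x)$ is within $M\theta$ of an average of $Dv$ over that ball, and $|D^2\tilde v(x)|\leq C_nM/(\theta\rho(x))$.
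\end{lemma}

\begin{proof}
Whitney's construction gives a cover of $V_\rho$ by balls $B(x_j,\rho(x_j))$ of bounded overlap, and a subordinate smooth partition of unity with $|D^k\zeta_j|\leq C_n\rho^{-k}$ for $k\leq2$. A small multiple $\hat\rho$ of $\sum\rho(x_j)\zeta_j$ satisfies $\rho/C_n\leq\hat\rho\leq\rho$, $|D\hat\rho|\leq1$ and $|D^2\hat\rho|\leq1/\rho$. Put $\tilde v(x)=(v*\varphi_{\theta\hat\rho(x)})(x)$. The map $(x,t)\mapsto v*\varphi_t(x)$ has $t$-derivative at most $M$ and second derivatives at most $C_nM/t$. The chain rule gives the assertions.
\end{proof}

\subsection{Proof of Lemma \ref{chain}}

For $t>0$ define
\[
\Theta(x,t)=\sum_{Q\in\cB_\delta}\Bigl(2-\frac{t+\delta\dist(x,Q)}{\ell(Q)}\Bigr)_+,\qquad
\rho_i(x)=\sup\{t\in(0,1]:\Theta(x,t)\geq i\lambda\delta\},
\]
with $\sup\emptyset=0$. The sum is locally finite, and
\begin{equation}\label{cone}
\Theta(y,s)\leq\Theta(x,t)\quad\text{if }s\geq t+\delta|x-y|.
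\end{equation}
Hence each $\rho_i$ is $\delta$-Lipschitz, and $1=\rho_0\geq\rho_1\geq\cdots$. On $V_i$ put $a_i(x)=a(x,\rho_i(x))$.

We first show that, for $s$ in the interval $J=(\rho_{i+1}(x),\rho_i(x)]$,
\begin{equation}\label{link}
|D_xF(x,s)-D_xF(x,\rho_i(x))|+\frac{|F(x,s)-F(x,\rho_i(x))|}{\rho_i(x)}\leq C\delta\,a_i(x).
\end{equation}
If $\{x\}\times J$ meets no box $\widehat Q$ with $Q\in\cB_\delta$, this is (S3). Suppose that it meets such a box. The term of $\Theta(x,\cdot)$ belonging to $Q$ has slope $-1/\ell(Q)$ on $(0,2\ell(Q))$, the other terms are nonincreasing, and $\Theta(x,\cdot)$ varies by at most $\lambda\delta$ on $J$. So $J$ has length at most $\lambda\delta\ell(Q)\leq\delta\rho_i(x)$, and \eqref{link} follows from (S1).

Next we show that, for $r=\rho_i(x)>0$,
\begin{equation}\label{density}
|V_{i+m}\cap B(x,r)|\leq C_\delta\,r^n/m,
\end{equation}
where $C_\delta$ depends on $n,K,\delta$. Let $y\in B(x,r)$. Then $\Theta(y,2r)\leq i\lambda\delta$, by \eqref{cone} if $r<1$ and trivially if $r=1$. If $y\in V_{i+m}$, it follows that $\Theta(y,0+)-\Theta(y,2r)\geq m\lambda\delta$. At most $C_\delta$ cubes of each size contribute to this difference, each by at most $2r/\ell(Q)$. So the cubes with $\ell(Q)>r$ contribute at most $C_\delta$ in all. By the Carleson condition, the contribution of the remaining cubes has integral at most $C_\delta r^n$ over $B(x,r)$. Chebyshev's inequality gives \eqref{density}. Taking $i=0$ and using \eqref{small}, we also see that $\rho_m\to0$ uniformly.

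Let $\tilde\rho_i$ be obtained from $\rho_i$ by Lemma \ref{moll}, with gauge $\rho_i$ and $\theta=1$. Then $|\tilde\rho_i-\rho_i|\leq\delta\rho_i$, $|D\tilde\rho_i|\leq2\delta$ and $|D^2\tilde\rho_i|\leq C/\rho_i$. With $F(x,0)=f(x)$, define
\[
f_i(x)=F(x,\tilde\rho_i(x)).
\]
To see that $f_i$ is quasiconformal, consider $F(x,\max(s,\tilde\rho_i(x)))$ for small $s>0$. Near each point, this map differs from the linear map $A=D_xF$ by a map of Lipschitz constant at most $C\delta|A|$, and $H(A)\leq C$. It is therefore locally bi-Lipschitz, with dilatation at most $C$. It is proper by (S1), hence a homeomorphism. Now let $s\to0$ and use (Q1).

By (S1), $f_i\to f$ locally uniformly. On $V_i$ we have $|Df_i-D_xF(\cdot,\rho_i)|\leq C\delta a_i$ and
\begin{equation}\label{fi}
|Df_i|\simeq a_i\simeq|(Df_i)^{-1}|^{-1},\qquad|D^2f_i|\leq Ca_i/\rho_i.
\end{equation}
Outside $V_i$ we have $Df_i=Df$ almost everywhere. With (S2), this proves (i).

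Let $g=g_{i,l}$. This map is the identity outside $V_i$. For $x\in V_i$ and $y=g(x)$ we have $f_i(y)=f_l(x)$, so (S1) gives $|x-y|\leq C(\rho_i(x)+\rho_i(y))$. As $\rho_i$ is $\delta$-Lipschitz and $\delta$ is small,
\begin{equation}\label{displ}
|x-y|\leq C\rho_i(x),\qquad\rho_i(y)\simeq\rho_i(x),\qquad a_i(y)\simeq a_i(x).
\end{equation}
Thus $g^{-1}(B(y,\rho_i(y)))$ lies in a ball $B$ about $y$ of radius $C\rho_i(y)$, and $|g(B)|\leq C\rho_i(y)^n$. By \eqref{density} and a covering argument, $V_{i+m}$ has density at most $C_\delta/m$ in $B$. Applying (Q3) to $g$ proves (iii).

In (ii) we need only consider $x\in V_l$. From \eqref{link}, and from (S2) if $\rho_{l+1}(x)=0$, we get for almost every such $x$
\[
|Df_{l+1}(x)-Df_l(x)|\leq C\delta a_l(x),\qquad|f_{l+1}(x)-f_l(x)|\leq C\delta\rho_l(x)a_l(x).
\]
Since $t\,a(x,t)$ increases with $t$, we have $\rho_la_l\leq\rho_ia_i$. By \eqref{fi} and \eqref{displ}, the point $y'=g_{i,l+1}(x)$ therefore satisfies $|y'-y|\leq C\delta\rho_i(y)$. It follows that $d(\tau(y),\tau(y'))\leq C\delta$ and $|Df_i(y')-Df_i(y)|\leq C\delta a_i(y)$. Hence $|Dg_{i,l+1}(x)-Dg(x)|\leq C\delta|Dg(x)|$. All these matrices have dilatation at most $C$, and (ii) follows.

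For (iv), note that on $V_l$ we have $|Dg|\simeq a_l/a_i\leq\rho_i/\rho_l$. The chain rule and \eqref{fi} then give $|D^2g|\leq C|Dg|/\rho_l$. Let $r=\rho_{i+m}(x)>0$. The ball $B(x,r)$ lies in $V_{i+m}$, and on it $|(Dg)^{-1}|^{-1}\simeq|Dg(x)|$. Its image thus contains a ball of radius $r|Dg(x)|/C$ about $g(x)$, and so $\rho_U(g(x))\geq r|Dg(x)|/C$. Therefore $|D(\sigma\circ g)|\leq C/r$ at $x$. Together with the bound for $D^2g$, this proves (iv).

Finally, suppose that $F$ is compact. Then $f_0=\id$, and there is a ball $B\supset V_1$ outside which $f$ and all the $f_l$ are the identity. Every assertion remains true if $\rho_0$ is replaced by a compactly supported gauge that is at most $1$ and equals $1$ on $N(B,2)$. \qed

\subsection{Proof of Lemma \ref{reset}}

We shall move from $\sigma$ to $\tau$ in small steps, each taken on a sparse subset of the set used for the previous step. The first lemma provides these sets.

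\begin{lemma}\label{between}
For each $\eta\in(0,1)$ there is $\eta'>0$ such that, if $U$ is $\eta'$-sparse for $\rho$, then there is a set $V\supset U$ that is $\eta$-sparse for $\rho$ and such that $U$ is $\eta$-sparse for $\rho_V$.
\end{lemma}

\begin{proof}
Let $\theta=20^{-n}\eta$. Let $V$ be the union of the open balls $B(y,s)$ with $0<s\leq\rho(y)$ in which $U$ has density greater than $\theta$. Those that meet $B(x,\rho(x))$ lie in $B(x,4\rho(x))$, where $U$ has density at most $C_n\eta'$. By the maximal theorem, $V$ is $\min(\eta,2^{-n})$-sparse if $\eta'$ is small. For $x\in V$, the ball $B(x,20\rho_V(x))$ has radius at most $\rho(x)$ by \eqref{small}, and it is not contained in $V$. So $U$ has density at most $\theta$ in this ball, and at most $\eta$ in $B(x,\rho_V(x))$.
\end{proof}

Next we need a small vector field with positive divergence on a given small set. Statements of this kind belong to the theory of null sets and singular measures, see \cite{ACP,DR,DM}. We claim no novelty for the form used here, but include a proof.

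\begin{lemma}\label{abp}
Let $U\subset B(0,1)$ be open with $|U|\leq\eta$, where $\eta$ is small in terms of $n$. There is a Lipschitz map $p:B(0,1)\to\R^n$ with $|p|\leq C_n\eta^{1/n}$ such that, almost everywhere, $Dp$ is symmetric, $0\leq Dp\leq I$, and $\tr Dp\geq1/2$ on $U$.
\end{lemma}

\begin{proof}
Let $P\subset U$ be compact. Choose a smooth $g:\R^n\to(0,2]$ with $g\geq1$ on $P$ and $\int g\leq2\eta$. On $B=B(0,3)$ consider the problem
\[
\det D^2u=g(y+Du(y)),\qquad u=0\text{ on }\partial B.
\]
By \cite[Theorem 7.1]{CNS}, a Dirichlet problem for $\det D^2u=\Psi(y,u,Du)$ on a ball, with $\Psi$ smooth and positive, has a smooth strictly convex solution if it has a smooth strictly convex subsolution with the same boundary values. Here $|y|^2-9$ is such a subsolution.

The map $T=\id+Du$ is injective and $\det DT\geq1$. Hence
\[
|Du(B)|=\int_Bg\circ T\leq\int_{\R^n}g\leq2\eta.
\]
By convexity, $Du(B)$ contains the open ball of radius $\frac16\max|u|$ about $0$, and $|Du|\leq\max|u|$ on $\overline B(0,2)$. So $|Du|\leq C_n\eta^{1/n}<1$ there, and $T(\overline B(0,2))\supset B(0,1)$ by Brouwer's theorem.

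Put $p=\id-T^{-1}=Du\circ T^{-1}$. Then $Dp\circ T=I-(I+D^2u)^{-1}$. On $T^{-1}(P)$ the matrix $D^2u$ has an eigenvalue at least $1$, so $\tr Dp\geq1/2$ on $P$. Let $P$ exhaust $U$ and take a uniform limit of a subsequence. The conditions on $Dp$ are closed and convex, so they persist.
\end{proof}

Fix $\epsilon$ and $R$, and put $\kappa=\epsilon/(2\sqrt n)$. Choose a smooth function $\omega$ on $\R$ that vanishes on $(-\infty,\kappa]$ and has $\omega'>0$ on $(\kappa,\infty)$. For $z=(\sigma,\tau)\in X\times X$, let $s_1\geq\dots\geq s_n$ be the square roots of the eigenvalues of $\tau^{-1}\sigma$, and define
\[
\Phi(z)=\phi(s_1,\dots,s_n)=\sum_{i,j}\omega\bigl(\log(s_i/s_j)\bigr).
\]
The function $\Phi$ is smooth, being the trace of a smooth function of the symmetric matrix $Y\otimes Y^{-1}$, where $Y=\tau^{-1/2}\sigma\tau^{-1/2}$. With $\Phi_0=\omega(2\kappa)/2$,
\begin{equation}\label{level}
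\Phi(z)\leq2\Phi_0\quad\text{implies}\quad\log(s_1/s_n)\leq2\kappa\quad\text{and}\quad d(\sigma,\tau)\leq\epsilon.
\end{equation}
Let $\langle A,B\rangle=\tr(A^TB)$ and $u\otimes b=ub^T$. Define a matrix $\xi_z$ and a quadratic form $q_z$ by the expansion
\[
\Phi((I+E)^*\sigma,\tau)=\Phi(z)+\langle\xi_z,E\rangle+q_z(E)+O(|E|^3).
\]
Where $\xi_z$ is invertible, Lemma \ref{abp} will decrease $\Phi$ on a sparse set. The function $\Phi$ is designed so that in the remaining case it has the kind of concavity that Iwaniec \cite{I} found for $H$.

\begin{lemma}\label{rank}
If $0<\Phi(z)\leq\Phi_0$ and $\xi_z$ is singular, then there are $u,b\in\R^n$ with
\[
\langle\xi_z,u\otimes b\rangle=0,\qquad\xi_zb\neq0,\qquad q_z(u\otimes b)<0.
\]
\end{lemma}

\begin{proof}
Acting on $\sigma$ and $\tau$ by the same matrix preserves $\Phi$ and conjugates $E$. So we may assume that $\tau=I$ and $\sigma=S^2$, where $S=\diag(s_i)$. Then $\Phi((I+E)^*\sigma,\tau)$ is the value of $\phi$ at the singular values of $S+SE$. Writing $\phi_i,\phi_{ij}$ for partial derivatives, we have $\xi_z=\diag(s_i\phi_i)$ and
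\[
s_i\phi_i=\sum_j\bigl(\omega'(\log(s_i/s_j))-\omega'(\log(s_j/s_i))\bigr).
\]
Since $\kappa<\log(s_1/s_n)\leq2\kappa$, we have $\phi_1>0>\phi_n$, and no such sum has terms of both signs. By hypothesis $\phi_k=0$ for some $k$. It follows that $|\log(s_k/s_j)|\leq\kappa$ for every $j$. Hence $s_1>s_k>s_n$, and $\phi_{kj}=0$ for all $j$.

Let $M$ be a matrix whose nonzero entries have both indices in $\{1,k,n\}$. By the perturbation formula for the three distinct singular values of this block, the first derivative of $\phi$ along the line through $S$ in direction $M$ is $\sum\phi_iM_{ii}$. The second derivative is
\[
\sum_{i,j}\phi_{ij}M_{ii}M_{jj}+\frac12\sum_{i<j}\Bigl(\frac{\phi_i-\phi_j}{s_i-s_j}(M_{ij}+M_{ji})^2+\frac{\phi_i+\phi_j}{s_i+s_j}(M_{ij}-M_{ji})^2\Bigr),
\]
with all indices in $\{1,k,n\}$. Take
\[
y=|\phi_1|^{-1/2}e_1+|\phi_n|^{-1/2}e_n,\qquad M=(e_k-ty)\otimes(e_k+ty).
\]
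The first derivative is $-t^2(1-1)=0$. The second is
\[
2t^2\Bigl(\frac1{s_1+s_k}-\frac1{s_n+s_k}\Bigr)+O(t^4),
\]
which is negative for small $t>0$. Take $u=S^{-1}(e_k-ty)$ and $b=e_k+ty$.
\end{proof}

\begin{lemma}\label{step}
There is $c=c(n,\epsilon,R)>0$, and for every $L\geq1$ there are $\eta>0$ and $L'\geq L$, with the following property. Let $\sigma,\tau$ be $(L,\rho)$-slow structures with $d(\tau,I)\leq R$ and $\Phi(\sigma,\tau)\leq\Phi_0$, and let $U$ be $\eta$-sparse for $\rho$. Then there is a bi-Lipschitz homeomorphism $\psi$, equal to the identity outside $V_\rho$, such that
\[
\Phi(\psi^*\sigma,\tau)\leq2\Phi_0\text{ on }V_\rho,\qquad\Phi(\psi^*\sigma,\tau)\leq\Phi_0-c\text{ on }U,
\]
and $\psi^*\sigma$ is $(L',\rho_U)$-slow on $U$.
\end{lemma}

\begin{proof}
Let $Z$ be the compact set of pairs with $d(\tau,I)\leq R$ and $\Phi_0/2\leq\Phi\leq\Phi_0$. Near a point of $Z$ where $\xi_z$ is singular, keep the vector $b$ of Lemma \ref{rank} fixed and project $u$ orthogonally to $(\xi_zb)^\perp$. The three conclusions of that lemma then hold in a neighbourhood. Using cutoffs and compactness, we obtain finitely many vectors $b_\nu$, $\nu\geq1$, and smooth compactly supported maps $u_\nu,u_\nu':X\times X\to\R^n$ such that
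\begin{equation}\label{uv}
\langle\xi_z,u_\nu\otimes b_\nu\rangle=0,\qquad
\Gamma_\nu(z):=-\tfrac12q_z(u_\nu\otimes b_\nu)=\langle\xi_z,u_\nu'\otimes b_\nu\rangle\geq0,
\end{equation}
and some $\Gamma_\nu$ is positive at each point of $Z$ where $\xi_z$ is singular. Here $u_\nu'$ is a multiple of $\xi_zb_\nu$. Let $\Gamma_0(z)$ be half the least eigenvalue of $\xi_z^T\xi_z$. Then $\Gamma=\sum_{\nu\geq0}\Gamma_\nu$ is positive on $Z$.

Let $t>0$ be small. In the rest of this proof, the constants in $O(\cdot)$ depend only on $n,\epsilon,R$, and not on $L$. Write $z=(\sigma(x),\tau(x))$. Suppose that $v$ is Lipschitz, $|v|\leq t^3\rho/L$, and $Dv=E+O(t^3)$ with $E=O(t)$. Then $\psi=\id+v$ is a bi-Lipschitz homeomorphism, equal to the identity outside $V_\rho$, and $d(\sigma\circ\psi,\sigma)=O(t^3)$. Therefore
\begin{equation}\label{taylor}
\Phi(\psi^*\sigma,\tau)=\Phi(z)+\langle\xi_z,E\rangle+q_z(E)+O(t^3),\qquad d(\psi^*\sigma,\sigma)=O(t).
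\end{equation}
We make a fixed number of such modifications. After each one, $\sigma$ is replaced by $\psi^*\sigma$ and $L$ is increased.

\smallskip
\emph{Oscillations.} Choose a smooth $\beta$ supported in $(-1,1)$ with $\sum_{k\in\Z}\beta(s-k)^2=1$, and put $\beta_k=\beta(\log_2\rho-k)$. Fix $\nu\geq1$ and a parity. For large $\mu$ let $\vartheta_k=\mu2^{-k}\,b_\nu\cdot x$ and
\[
v=\sum_k\frac{2^k}\mu\Bigl(t\beta_ku_\nu(z)\sin\vartheta_k+\frac{t^2}2\beta_k^2u_\nu'(z)\sin2\vartheta_k\Bigr).
\]
The sum is over $k$ of the chosen parity, so its terms have disjoint supports. As $\mu\to\infty$, both $|v|/\rho$ and $|Dv-E|$ tend to zero uniformly, at a rate depending on $L$, where
\[
E=\sum_k\bigl(t\beta_ku_\nu(z)\cos\vartheta_k+t^2\beta_k^2u_\nu'(z)\cos2\vartheta_k\bigr)\otimes b_\nu.
\]
Fix $\mu$ large in terms of $L$ and $t$. The field $E$ is slow for $\rho$, with a constant depending on $L$ and $\mu$. We can therefore mollify $v$ by Lemma \ref{moll}, with gauge $\rho$ and small $\theta$, so that \eqref{taylor} applies. The new structure is slow for $\rho$, with a constant depending on $L$ and $t$. Since $\cos2\vartheta-2\cos^2\vartheta=-1$, equations \eqref{uv} and \eqref{taylor} show that $\Phi$ changes by
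\[
-t^2\,\Gamma_\nu(z)\sum_k\beta_k^2+O(t^3).
\]
Carry this out for each $\nu\geq1$ and both parities in succession. Each modification moves $z$ by $O(t)$, so the total change of $\Phi$ is $-t^2\sum_{\nu\geq1}\Gamma_\nu(z)+O(t^3)$.

\smallskip
\emph{Correction on $U$.} Take the balls and the partition of unity $\zeta_j$ from the proof of Lemma \ref{moll}. On the $j$-th ball let $p_j$ be given by Lemma \ref{abp}, rescaled, for the part of $U$ in that ball. Thus $|p_j|\leq C_n\eta^{1/n}\rho$. Put
\[
v=-t^2\xi_z\sum_j\zeta_jp_j,\qquad P=\sum_j\zeta_jDp_j.
\]
The matrix $P$ is symmetric, $0\leq P\leq I$, and $\tr P\geq1/2$ on $U$. If $\eta$ is small in terms of $t$ and the current $L$, then $|v|\leq t^3\rho/2L$ and $Dv=-t^2\xi_zP+O(t^3)$.

Mollify $v$ with gauge $\rho_U$ and $\theta=t$. By \eqref{small}, for small $\eta$ the field $\xi_z$ varies by $O(t)$ on the balls used, and $v$ changes by at most $t^3\rho/2L$. Hence \eqref{taylor} applies with $E=-t^2\xi_zP'$, where $P'$ is an average of $P$ on $U$ and equals $P$ elsewhere. The field $P'$ has the properties listed for $P$. Thus
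\[
\langle\xi_z,E\rangle=-t^2\tr(\xi_z^T\xi_zP')
\]
is nonpositive on $V_\rho$, and at most $-t^2\Gamma_0(z)$ on $U$. The resulting structure is $(L',\rho_U)$-slow on $U$.

\smallskip
Let $\psi$ be the composition of all these maps, and let $z$ again refer to the original structures. Then $\Phi(\psi^*\sigma,\tau)$ is at most $\Phi(z)+O(t^3)$ on $V_\rho$, and at most $\Phi(z)-t^2\Gamma(z)+O(t^3)$ on $U$. At each point either $z\in Z$ or $\Phi(z)<\Phi_0/2$. The lemma follows on choosing $t$ small in terms of $n,\epsilon,R$.
\end{proof}

We can now prove Lemma \ref{reset}. Let $\tau_l=[\sigma,\tau]_{l/p}$ for $0\leq l\leq p$. By \eqref{convex} these structures are $(L,\rho)$-slow and lie within $R$ of $I$, and $d(\tau_l,\tau_{l+1})\leq2R/p$. By uniform continuity we can fix $p=p(n,\epsilon,R)$ so that $\Phi(\cdot,\tau_l)\leq\Phi_0-c$ implies $\Phi(\cdot,\tau_{l+1})\leq\Phi_0$.

Put $L_0=\max(L,1)$. For $l<p$ let $\eta_l$ and $L_{l+1}$ be given by Lemma \ref{step} for $L_l$, and put $\eta_p=(2L_p)^{-n}$. If $\eta$ is small, repeated use of Lemma \ref{between} gives sets
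\[
V_\rho=U_0\supset U_1\supset\dots\supset U_p\supset U_{p+1}=U
\]
such that $U_{l+1}$ is $\eta_l$-sparse for $\rho^l$. Here $\rho^0=\rho$, and $\rho^l=\rho_{U_l}$ for $l\geq1$. Define $w=l/p$ on $U_l\setminus U_{l+1}$ for $l<p$, and $w=1$ on $U_p$. These choices do not involve $\sigma$ or $\tau$.

Start from $\sigma_0=\sigma$. Suppose that on $U_l$ the structure $\sigma_l$ is $(L_l,\rho^l)$-slow and $\Phi(\sigma_l,\tau_l)\leq\Phi_0$. Lemma \ref{step} gives a map $\psi_l$, equal to the identity outside $U_l$, such that $\sigma_{l+1}=\psi_l^*\sigma_l$ satisfies the same conditions with $l+1$ in place of $l$. Put $\psi=\psi_0\cdots\psi_{p-1}$. For $l<p$ we have $\psi^*\sigma=\sigma_{l+1}$ and $\Phi(\sigma_{l+1},\tau_l)\leq2\Phi_0$ on $U_l\setminus U_{l+1}$. On $U_p$ we have $\Phi(\psi^*\sigma,\tau)\leq\Phi_0$. The required estimate follows from \eqref{level}. Finally $L_p/\rho^p\leq1/\rho_U$ on $U$ by \eqref{small}, so $\psi^*\sigma$ is $(1,\rho_U)$-slow. \qed

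\subsection{Proof of Lemma \ref{smooth}}\label{secsmooth}

Where $f$ is close to an affine map we smooth it by convolution. Elsewhere we use topology, and we must keep the region where this happens Carleson.

\subsubsection{Flat cubes}

For a grid cube $Q$ let $A_Q$ be the mean of $Df$ over $Q$, and put $a_Q=a(x_Q,\ell(Q))$. For small $\gamma>0$, call $Q$ \emph{$\gamma$-flat} if
\[
|f(y)-f(x_Q)-A_Q(y-x_Q)|\leq\gamma\,\ell(Q)\,a_Q\qquad\text{on }B_Q=B(x_Q,\ell(Q)/\gamma).
\]
For such a cube $|A_Q|\simeq a_Q\simeq|A_Q^{-1}|^{-1}$ by (Q2). On $\frac12B_Q$, for $\lambda\ell(Q)\leq t\leq\ell(Q)$, we also have
\begin{equation}\label{flat}
t^{-1}|f*\varphi_t-f|+|D(f*\varphi_t)-A_Q|+t|D^2(f*\varphi_t)|\leq C\gamma\,a_Q.
\end{equation}
In each $Q\in\cD_0$ select the maximal grid cubes $Q'$ with $|A_{Q'}-A_Q|>\gamma a_{Q'}$. Repeat this inside each selected cube, and so on. The selected cubes are called \emph{$\gamma$-stopping}. The following estimate is of a known type, compare \cite{Az}.

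\begin{lemma}\label{carleson}
The grid cubes that are $\gamma$-stopping or not $\gamma$-flat form a Carleson family $\cB$, with constant depending only on $n,K,\lambda,\gamma$.
\end{lemma}

\begin{proof}
In this proof, constants $M$ depend on these four parameters. We first show that
\begin{equation}\label{weighted}
\sum_{Q\in\cB,\,Q\subset Q_0}a_Q^2|Q|\leq Ma_{Q_0}^2|Q_0|.
\end{equation}
The mean $A_Q$ is continuous under uniform convergence. So if $Q$ is not flat, (Q1) shows that $a_Q^2|Q|\leq M\ell(Q)^{-2}\int_{B_Q}|f-A|^2$ for every affine map $A$. Dorronsoro's inequality \cite{Do} states that
\[
\sum_Q\ell(Q)^{-2}\inf_A\int_{B_Q}|u-A|^2\leq M\int|Du|^2\qquad\text{for }u\in W^{1,2}(\R^n).
\]
Apply it to $f-f(x_{Q_0})$ multiplied by a cutoff equal to $1$ on $2B_{Q_0}$, and use (Q2). This gives \eqref{weighted} for the cubes that are not flat.

The means $A_Q$ form a martingale, and its increments between successive generations of stopping cubes are orthogonal. Hence the stopping cubes inside a stopping cube $Q$ contribute at most $M\int_Q|Df|^2+a_Q^2|Q|\leq Ma_Q^2|Q|$. Sum this over the maximal stopping cubes in $Q_0$, using $a_Q^n|Q|\simeq|f(Q)|$ and H\"older's inequality. This proves \eqref{weighted}.

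Let $E$ be the union of the maximal grid cubes $Q\subset Q_0$ with $a_Q<\theta a_{Q_0}$. Then $|f(E)|\leq C\theta^n|f(Q_0)|$, so by (Q3) we can fix $\theta$ such that $|E|\leq|Q_0|/2$. By \eqref{weighted}, the cubes of $\cB$ in $Q_0$ that lie in none of these maximal cubes have total measure at most $M\theta^{-2}|Q_0|$. Repeat the argument in each maximal cube and sum the geometric series.
\end{proof}

\subsubsection{Results from topology}

Call a compactly supported diffeomorphism of $\R^n$ \emph{trivial} if it is smoothly isotopic to the identity with compact support. The trivial diffeomorphisms form a group that is invariant under conjugation by any diffeomorphism. By rescaling, each compactly supported isotopy class has a representative supported in any given ball.

The first result holds in all dimensions \cite[Theorem 5.1]{EK}.
\begin{itemize}
\item[(T1)] Let $\Omega\subset\R^n$ be open, $P\subset\Omega$ compact, and $Z'$ a neighbourhood of a closed set $Z$. For each $\epsilon>0$ there is $\delta>0$ with the following property. If $g:\Omega\to\R^n$ is an embedding with $\|g\|\leq\delta$ and $g=\id$ on $\Omega\cap Z'$, then some homeomorphism $\psi$ with compact support in $\Omega$ satisfies $\|\psi\|\leq\epsilon$, $\psi=g$ on $P$, and $\psi=\id$ on $Z$.
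\end{itemize}
The others require $n\neq4$.
\begin{itemize}
\item[(T2)] Every homeomorphism of $\R^n$ can be approximated by diffeomorphisms in the fine topology.
\item[(T3)] Let $\psi$ be a homeomorphism with compact support in an open cube $\Omega$. Let $P\subset\Omega$ be empty, or a closed cube near which $\psi$ is a local diffeomorphism. Then $\psi$ is a uniform limit of trivial diffeomorphisms that have compact support in $\Omega$ and agree with $\psi$ near $P$.
\item[(T4)] Let $Z\subset\R^n$ be a closed polyhedron with bounded complement. The homeomorphisms of $\R^n$ that are local diffeomorphisms near $Z$ fall into finitely many classes with the following property. For $\psi,\psi'$ in the same class there are homeomorphisms $\theta$, equal to the identity near $Z$ and with $\|\theta\|$ arbitrarily small, such that $\psi\theta\psi'^{-1}$ is a diffeomorphism.
\item[(T5)] The trivial diffeomorphisms have finite index among the compactly supported ones.
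\end{itemize}

For $n\leq3$, a homeomorphism that is a local diffeomorphism near a closed set can be finely approximated by diffeomorphisms that agree with it near that set \cite{Mo,Mu}. This gives (T2)--(T4), apart from the word ``trivial''.

For $n\geq5$, consider the smooth structures on $\R^n$ that are standard near a closed set $Z$. Their concordance classes relative to $Z$ correspond naturally to the homotopy classes of maps $\R^n\to TOP/O$ that send a neighbourhood of $Z$ to the base point \cite[Essay IV, Theorem 10.1]{KS}. Concordant structures are related by a diffeomorphism that is the identity near $Z$ and is as close to the identity as we wish in the fine topology \cite[Essay I, Theorem 4.1]{KS}. The space $TOP/O$ is simply connected and has finite homotopy groups, by \cite[Essay V, \S5]{KS} and \cite{KM}. Applied to pulled back structures, these facts give (T2) and (T4).

For (T3), let $Z$ be the complement of an open cube that is slightly smaller than $\Omega$ and contains $P\cup\supp\psi$. The Alexander isotopy shows that the structure pulled back by $\psi$ is concordant to the standard one relative to $Z$. As $P$ is empty or contractible and $TOP/O$ is simply connected, the same holds relative to $Z\cup P$.

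In all these dimensions, an approximation in (T3) can be made trivial by composing it with a diffeomorphism supported in a tiny ball in $\Omega\setminus P$. Statement (T5) is due to Smale \cite{Sm} for $n=2$ and to Cerf \cite{C1} for $n=3$. For $n\geq5$ it follows from \cite{C2,KM}.

\subsubsection{Moves}

A \emph{move of size $r$} is a product of homeomorphisms, its \emph{pieces}, with compact supports in a locally finite family of disjoint open cubes of diameter at most $r$. It is \emph{smooth} if each piece is a trivial diffeomorphism.

In the next three lemmas, a unit cube is an element of $\cD_0$, and $E(u)$ is the closed $u$-neighbourhood of $E$ in the maximum norm. Colour the unit cubes with $p=2^n$ colours according to the parities of their coordinates. For cubes of one colour, the sets $Q(1/3)$ are disjoint. Put $u_i=3^{-i}/10$.

\begin{lemma}\label{extend}
There is $C_n$ with the following property. If $g:N(E,C_nr)\to\R^n$ is an embedding with $\|g\|\leq r$, then $g$ agrees on $E$ with a product of $p$ moves of size $C_nr$ whose cubes lie in $N(\supp g,C_nr)$.
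\end{lemma}

\begin{proof}
Rescale so that $r$ is a small constant depending on $n$. Let $E_i$ be the union of the unit cubes of colour at most $i$ that meet $E$. Put $g_0=g$, and suppose that $g_{i-1}=\id$ on $E_{i-1}(u_{i-1})$. For each cube $Q$ of colour $i$ that meets $E$, (T1) gives a piece supported in $\inter Q(1/3)$, equal to $g_{i-1}$ on $Q(u_i)$ and to $\id$ on $E_{i-1}(u_i)$. We omit this piece if $g_{i-1}=\id$ on $Q(1/3)$. The pieces form a move $\psi_i$, and $g_i=\psi_i^{-1}g_{i-1}$ is the identity on $E_i(u_i)$. Only finitely many configurations occur up to translation, so the tolerances in (T1) can be chosen backwards from $i=p$ in terms of $n$ alone. At the end, $g=\psi_1\cdots\psi_p$ on $E$.
\end{proof}

From now on $n\neq4$. Call a diffeomorphism $s$ \emph{$\Lambda$-bounded at scale $r$} on a set if, at each point $x$ of that set,
\[
|Ds|+r|D^2s|\leq\Lambda\,a(x,r),\qquad|(Ds)^{-1}|\leq\Lambda/a(x,r).
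\]
When no set is named, we mean $\R^n$. The next lemma converts the finiteness in (T4) into uniform estimates.

\begin{lemma}\label{cube}
Let $0<u\leq1/10$ and $\epsilon'>0$. There is $\epsilon=\epsilon(n,u,\epsilon')>0$, and for all $K,\Lambda$ there is $\Lambda'$, such that the following holds at scale $1$. Let $Q$ be a unit cube and $E$ a union of unit cubes. Let $s$ be a diffeomorphism with $\|f^{-1}s\|\leq\epsilon$ that is $\Lambda$-bounded on $Q(1/3)\cap E(u)$. Then there is a trivial diffeomorphism $k$, supported in $\inter Q(1/3)$ and with $\|k\|\leq\epsilon'$, such that $sk$ is $\Lambda'$-bounded on $Q(1/3)\cap(E\cup Q)(u/3)$.
\end{lemma}

\begin{proof}
We may take $Q=[0,1]^n$ and fix one of the finitely many configurations of $E$ near $Q$. Composing $f$ and $s$ with a similarity, we may assume that $f$ fixes $0$ and $e_1$. We treat all such pairs $(f,s)$ together.

Let $\gamma>0$. By (Q1) and the Arzel\`a--Ascoli theorem, the pairs fall into finitely many classes such that, for $(f,s)$ and $(f_*,s_*)$ in the same class, the map
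\[
g=s^{-1}s_*=(s^{-1}f)(f^{-1}f_*)(f_*^{-1}s_*)
\]
moves points of $Q(1/3)$ by at most $3\epsilon$, and is $\gamma$-close to the identity in $C^1$ on $Y=Q(0.3)\cap E(0.9u)$. Its second derivative is uniformly bounded on $Y$. Fix one pair $(f_*,s_*)$ in each class.

Let $\beta$ be a fixed cutoff, supported in $Y$ and equal to $1$ on $Q(1/4)\cap E(0.8u)$. For small $\gamma$, the map $\id+\beta(g-\id)$ is a trivial diffeomorphism with displacement at most $\epsilon$ and uniform $C^2$ bounds. Replace $s$ by its composition with this map. The new $s$ is still uniformly bounded on $Q(1/3)\cap E(u)$. The new $g=s^{-1}s_*$ moves points of $Q(1/3)$ by at most $4\epsilon$ and is the identity on $Q(1/4)\cap E(0.8u)$.

If $\epsilon$ is small, (T1) gives a homeomorphism $\psi_s$ supported in $\inter Q(1/4)$, equal to $g$ on $Q(u)$ and to the identity on $E(u/2)$, with $\|\psi_s\|\leq\min(u,\epsilon')/10$. It is a local diffeomorphism near
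\[
Z=Q(u/2)\cup E(u/3)\cup(\R^n\setminus\inter Q(1/4)).
\]
Subdivide each class according to the class of $\psi_s$ in (T4), and fix a member $s_1$ of each of the finitely many subclasses. For $s$ in the subclass of $s_1$, (T4) gives a diffeomorphism $k=\psi_s\theta\psi_{s_1}^{-1}$ with $\|k\|\leq\epsilon'/2$. It is the identity on $E(u/3)$ and outside $Q(1/4)$. On $\psi_{s_1}(Q(u/2))$, which contains $Q(u/3)$, we have
\[
sk=s\,\psi_s\,\psi_{s_1}^{-1}=s_*\psi_{s_1}^{-1}=s_1.
\]
There are only finitely many maps $s_1$, so $sk$ satisfies a uniform bound on the required set. Finally, by (T5), $k$ becomes trivial after composition with one of finitely many fixed diffeomorphisms supported in a tiny ball in $Q$. This preserves uniform boundedness.
\end{proof}

\begin{lemma}\label{regular}
Let $s$ be a diffeomorphism with $\|f^{-1}s\|\leq r$.
\begin{enumerate}
\item Suppose that $s$ is $\Lambda$-bounded at scale $r$ outside a set $Y$. Then there are smooth moves $k_1,\dots,k_p$ of size $C_nr$, with cubes in $N(Y,C_nr)$, such that $sk_1\cdots k_p$ is $\Lambda'$-bounded at scale $r$. Here $\Lambda'=\Lambda'(n,K,\Lambda)$.
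\item Suppose that $s$ and $s'=sg_1\cdots g_q$ are both $\Lambda$-bounded at scale $r$, where the $g_i$ are smooth moves of size $r$ with cubes in $Y$. Then there is a smooth isotopy $S(x,t)$, $0\leq t\leq r$, from $s$ to $s'$ that is stationary outside $N(Y,C_{n,q}r)$ and satisfies
\[
|f^{-1}(S)-x|\leq C_{n,q}r,\qquad|DS|+r|D^2S|\leq\Lambda'a(x,r),\qquad|(D_xS)^{-1}|\leq\Lambda'/a(x,r).
\]
Here $\Lambda'=\Lambda'(n,K,\Lambda,q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Rescale so that $r$ is a small constant depending on $n$. After increasing $\Lambda$, we may measure boundedness at scale $1$. Let $E_i$ be the union of all unit cubes of colour at most $i$. Suppose that the current map $sk_1\cdots k_{i-1}$ is uniformly bounded on $E_{i-1}(u_{i-1})$. For each $Q$ of colour $i$, do nothing if the current map is $\Lambda$-bounded on $Q(1/3)$. Otherwise take a piece from Lemma \ref{cube}. These pieces form $k_i$, and the new map is uniformly bounded on $E_i(u_i)$. The tolerances are again chosen backwards. A cube is used only if $Q(1/3)$ meets $Y$ or the cube of an earlier piece. This proves (i).

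The conclusion of Lemma \ref{cube} involves only the restriction of the current map to $Q(1/3)$. With $f$ and $\Lambda$ fixed, we can therefore choose each piece as a function of $Q$ and of that restriction. We obtain an operator $\cR s=sk_1\cdots k_p$, defined for all diffeomorphisms $s$ with $\|f^{-1}s\|\leq r$, with three properties. Its values are $\Lambda'$-bounded, it fixes every $\Lambda$-bounded map, and its pieces near a point $x$ depend only on the restriction of $s$ to $B(x,C_nr)$.

(ii) Use this operator with $(q+1)r$ in place of $r$, and with $\Lambda$ increased so that it fixes $s$ and $s'$. Group the pieces of each $g_i$ according to the cell of the lattice $r\Z^n$ that contains the centre of their cube, and colour these cells periodically with a large period. This splits the $g_i$ into at most $C_{n,q}$ moves, each of the form $g=\prod g_\alpha$. Here the $g_\alpha$ are trivial diffeomorphisms supported in balls of radius $C_nr$, and the balls are separated by as large a multiple of $r$ as we need. Let $\tilde s$ and $\tilde sg$ be consecutive partial products. It suffices to join $\cR\tilde s$ to $\cR(\tilde sg)$.

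By locality,
\[
(\cR\tilde s)^{-1}\cR(\tilde sg)=\prod_\alpha h_\alpha,\qquad h_\alpha=(\cR\tilde s)^{-1}\cR(\tilde sg_\alpha),
\]
where the $h_\alpha$ are supported in balls of radius $C_{n,q}r$ that meet $Y$ and have disjoint doubles. Each $h_\alpha$ is trivial. Indeed, $h_\alpha=k_p^{-1}\cdots k_1^{-1}g_\alpha k_1'\cdots k_p'$, where $k_i$ and $k_i'$ differ in finitely many pieces, so that $k_i^{-1}k_i'$ is trivial. Now apply $p$ times the identity $k^{-1}gk'=(k^{-1}gk)(k^{-1}k')$.

Rescale the $h_\alpha$ to the unit ball. They belong to the set of trivial diffeomorphisms $h$ supported there with $|Dh|+|D^2h|+|(Dh)^{-1}|\leq M$, where $M=M(n,K,\Lambda,q)$. This set is totally bounded in $C^1$. So every element is joined by a straight segment of diffeomorphisms to one of finitely many fixed elements. Each of those has a fixed isotopy to the identity, which we may conjugate by a radial map to have support in $B(0,2)$. We thus obtain isotopies of all the $h_\alpha$ with uniform $C^2$ bounds in space and time. Perform them simultaneously and compose with $\cR\tilde s$. Finally concatenate over the successive moves, making each isotopy stationary near its ends.
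\end{proof}

\subsubsection{Construction of the smoothing}

Let $c_j=f*\varphi_{r_j}$, and let $G_j$ be the union of the $\gamma_0$-flat cubes in $\cD_j$. Here $\gamma_0$ is small in terms of $n,K,\lambda$. By \eqref{flat} and (Q2), on $N(G_j,C_nr_j)$ the map $c_j$ is $C$-bounded at scale $r_j$, is injective on balls of radius $2r_j$, and satisfies $|f^{-1}c_j(x)-x|\leq r_j$. Hence it is an embedding there. In what follows, no constant $C_n$ depends on $\lambda$.

We construct diffeomorphisms $s_j$ and closed sets $Y_j\supset\R^n\setminus G_j$ such that
\begin{equation}\label{induct}
\|f^{-1}s_j\|\leq M_nr_j,\qquad s_j\text{ is $\Lambda_1$-bounded at scale }r_j,\qquad s_j=c_j\text{ outside }Y_j.
\end{equation}
The constants $M_n$ and $\Lambda_1=\Lambda_1(n,K)$ are independent of $j$. To begin, let $Y_0=\R^n$, and obtain $s_0$ from (T2) and Lemma \ref{regular}(i). Given $s_j$, put $T_j=Y_j\cup(\R^n\setminus G_{j+1})$ and proceed in four steps.

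\smallskip
\emph{Step 1.} Take a cutoff $\beta$ that is $0$ on $N(T_j,r_j)$ and $1$ outside $N(T_j,2r_j)$, with $|D^k\beta|\leq C_nr_j^{-k}$ for $k\leq2$. Consider the maps
\begin{equation}\label{lower}
s_j+u\beta(c_{j+1}-c_j),\qquad0\leq u\leq1.
\end{equation}
On the support of $\beta$ we have $s_j=c_j$, and \eqref{flat} applies. So these maps are $C$-bounded at scale $r_j$ and satisfy the first inequality of \eqref{induct}. Being proper local diffeomorphisms, they are diffeomorphisms. Let $s'$ be the map at $u=1$.

\smallskip
\emph{Step 2.} Apply Lemma \ref{extend} to $f^{-1}c_{j+1}$ and the set $G_{j+1}$. This gives a homeomorphism $h$ of $\R^n$ with
\begin{equation}\label{model}
h=c_{j+1}\text{ on }G_{j+1},\qquad\|f^{-1}h\|\leq C_nr_{j+1}.
\end{equation}
The map $s'^{-1}h$ is supported in $N(T_j,2r_j)$ and has displacement at most $C_nr_j$. By Lemma \ref{extend} it is a product of $p$ moves of size $C_nr_j$, with cubes in a set $T_j'=N(T_j,C_nr_j)$. Approximate every piece by (T3), and compose $s'$ with the resulting smooth moves. We obtain a diffeomorphism $s''$ that equals $h$ outside $T_j'$, with $\|s''^{-1}h\|$ as small as we wish.

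\smallskip
\emph{Step 3.} Let $Q\in\cD_j$ meet $T_j'$ and lie in $G_{j+1}$. On $\inter Q$ the map $s''^{-1}h$ is a smooth embedding close to the identity. By (T1) and (T3), there is a trivial diffeomorphism supported in $\inter Q$, with displacement at most $r_{j+1}$, that agrees with $s''^{-1}h$ on the concentric cube $(1-\lambda)Q$. Compose $s''$ with the smooth move formed by these pieces, and call the result $s'''$.

Let $Y'$ be the union of the cubes of $\cD_j$ not contained in $G_{j+1}$ and of the closed collars $\overline{Q\setminus(1-\lambda)Q}$ of the cubes of $\cD_j$ that meet $T_j'$. Then $s'''=c_{j+1}$ outside $Y'$, and $\|h^{-1}s'''\|\leq2r_{j+1}$.

\smallskip
\emph{Step 4.} Apply Lemma \ref{regular}(i) to $s'''$ and $Y'$, with $r=C_nr_{j+1}$. Let $s_{j+1}$ be the result, and put $Y_{j+1}=N(Y',C_nr_{j+1})$ for a suitable $C_n$. The bounds that enter this step come only from \eqref{flat} and \eqref{model}, and not from $s_j$. So \eqref{induct} holds for $j+1$, with fixed constants $M_n$ and $\Lambda_1$.

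\smallskip
The map $s_{j+1}$ is obtained from $s'$ by $2p+1$ smooth moves of size $C_nr_j$, and both maps are $C$-bounded at scale $r_j$. Lemma \ref{regular}(ii) gives an isotopy between them that is stationary outside a set $T_j''=N(T_j,C_nr_j)\supset T_j'$. As $t$ decreases from $r_j$ to $r_{j+1}$, let $F(\cdot,t)$ run through \eqref{lower} and then through this isotopy. Use a fixed smooth reparametrization that is constant near the junctions. Then $F$ is smooth and satisfies (S1).

Let $\cT_j$ consist of the cubes of $\cD_j$ that meet $T_j''$, and put $\cT=\bigcup\cT_j$. If $Q\in\cD_j\setminus\cT_j$, then on $\widehat Q$ the map $F(\cdot,t)$ is a convex combination of $c_j$ and $c_{j+1}$, with coefficients depending only on $t$.

We claim that $\cT$ is Carleson if $\lambda$ is small. A cube $Q'\in\cT_{j+1}$ lies within $C_nr_{j+1}$ of $Y'\cup(\R^n\setminus G_{j+2})$. Call it a \emph{root} if it lies within $C_nr_j$ of a cube of $\cD_{j+1}\cup\cD_{j+2}$ that is not $\gamma_0$-flat. If it is not a root, then it lies within $C_nr_{j+1}$ of $\partial Q$ for some $Q\in\cT_j$. In that case choose one such $Q$ as its \emph{parent}. The cubes with parent $Q$ have total measure at most $C_n\lambda|Q|$. We now fix $\lambda$ so that $C_n\lambda\leq1/2$. Then $Q$ and all its descendants have total measure at most $2|Q|$, and they lie within $C_n\ell(Q)$ of $Q$.

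Let $Q_0$ be a grid cube, and follow the parents of a member of $\cT$ inside $Q_0$. We reach either a cube of side $\ell(Q_0)$ or a smaller root, in both cases within $C_n\ell(Q_0)$ of $Q_0$. There are at most $C_n$ cubes of the first kind, and the roots form a Carleson family by Lemma \ref{carleson}. This proves the claim.

In particular, almost every $x$ lies in only finitely many cubes of $\cT$. Since $Dc_j\to Df$ at Lebesgue points of $Df$, (S2) follows.

For (S3), let $\cB_\delta$ be the union of $\cT$ and the family of Lemma \ref{carleson}, with $\gamma$ a small multiple of $\min(\delta,1)$. If $Q\notin\cB_\delta$, then \eqref{flat} gives
\[
\ell(Q)^{-1}|F-f|+|D_xF-A_Q|\leq C\gamma\,a_Q\quad\text{on }\widehat Q.
\]
Take a segment $\{x\}\times[s,t]$ as in (S3), and grid cubes $Q'\subset Q$ with $(x,s)\in\widehat{Q'}$ and $(x,t)\in\widehat Q$. Neither these cubes nor those between them are stopping, so $|A_{Q'}-A_Q|\leq\gamma(a_{Q'}+a_Q)$. Both are flat, so $a_{Q'}\simeq|A_{Q'}|$ and $a_Q\simeq|A_Q|$. For small $\gamma$ it follows that $a_{Q'}\leq Ca_Q$. The left side of the inequality in (S3) is then at most $C\gamma\,a(x,t)$. This proves part (i) of Lemma \ref{smooth}.

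For part (iii), start instead from $s_0=\id$ and let $Y_0$ be a large closed ball. For each $\gamma$, the cubes of Lemma \ref{carleson} lie in a bounded set, and $c_j=\id$ outside $B(0,2)$. Since $\sum r_j<\infty$, all the sets $T_j''$ lie in one bounded set. Hence $F$ is compact.

For part (ii), in any dimension, take $F(x,t)=f*\varphi_t(x)$. By (Q1), the distance from $D_xF(x,t)/a(x,t)$ to $SO(n)$ tends to zero uniformly as $K\to1$. Thus (S1) holds and $R(F)\to0$. The proofs of (S2) and (S3) just given apply with $\cT=\emptyset$. \qed

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, Structure of null sets in the plane and applications, \emph{European Congress of Mathematics}, Eur. Math. Soc., 2005, 3--22.

\bibitem{Az} J. Azzam, Bi-Lipschitz parts of quasisymmetric mappings, \emph{Rev. Mat. Iberoam.} 32 (2016), 589--648.

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations I. Monge--Amp\`ere equation, \emph{Comm. Pure Appl. Math.} 37 (1984), 369--402.

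\bibitem{C1} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem{C2} J. Cerf, La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie, \emph{Publ. Math. IH\'ES} 39 (1970), 5--173.

\bibitem{DRS} G. C. David, M. Romney and R. Schul, Factorization and piecewise affine approximation of bi-Lipschitz mappings on large sets, arXiv:2409.05825.

\bibitem{DM} L. De Masi and A. Marchese, Lipschitz solvability of prescribed Jacobian and divergence for singular measures, arXiv:2603.28912.

\bibitem{DR} G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016), 1017--1039.

\bibitem{Do} J. R. Dorronsoro, A characterization of potential spaces, \emph{Proc. Amer. Math. Soc.} 95 (1985), 21--31.

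\bibitem{EK} R. D. Edwards and R. C. Kirby, Deformations of spaces of imbeddings, \emph{Ann. of Math.} 93 (1971), 63--88.

\bibitem{FM} A. Fletcher and V. Markovic, Decomposing diffeomorphisms of the sphere, \emph{Bull. Lond. Math. Soc.} 44 (2012), 599--609.

\bibitem{FV} A. Fletcher and V. Vellis, Decomposing multitwists, arXiv:2106.00054.

\bibitem{FH} M. Freedman and Z.-X. He, Factoring the logarithmic spiral, \emph{Invent. Math.} 92 (1988), 129--138.

\bibitem{G1} F. W. Gehring, Extension theorems for quasiconformal mappings in $n$-space, \emph{J. Analyse Math.} 19 (1967), 149--169.

\bibitem{G2} F. W. Gehring, The $L^p$-integrability of the partial derivatives of a quasiconformal mapping, \emph{Acta Math.} 130 (1973), 265--277.

\bibitem{G3} F. W. Gehring, Topics in quasiconformal mappings, \emph{Proceedings of the International Congress of Mathematicians (Berkeley, 1986)}, 62--80.

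\bibitem{HM} S. M. Hashemi and G. J. Martin, The generic failure of lower-semicontinuity for the linear distortion functional, arXiv:2302.01446.

\bibitem{HL} Z. He and J. Liu, Factoring the higher dimensional quasiconformal mappings, \emph{Trans. Amer. Math. Soc.} 372 (2019), 5341--5353.

\bibitem{I} T. Iwaniec, The failure of lower semicontinuity for the linear dilatation, \emph{Bull. London Math. Soc.} 30 (1998), 55--61.

\bibitem{KM} M. Kervaire and J. Milnor, Groups of homotopy spheres I, \emph{Ann. of Math.} 77 (1963), 504--537.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton, 1977.

\bibitem{Mc} B. B. McMillan, Indecomposable quasiconformal maps of manifolds, arXiv:2605.21894.

\bibitem{Mo} E. E. Moise, \emph{Geometric topology in dimensions 2 and 3}, Springer, 1977.

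\bibitem{Mul} S. M\"uller, Uniform approximation of homeomorphisms by diffeomorphisms, arXiv:0901.1002.

\bibitem{Mu} J. Munkres, Obstructions to the smoothing of piecewise-differentiable homeomorphisms, \emph{Ann. of Math.} 72 (1960), 521--554.

\bibitem{N} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem{Sm} S. Smale, Diffeomorphisms of the 2-sphere, \emph{Proc. Amer. Math. Soc.} 10 (1959), 621--626.

\bibitem{Su} D. Sullivan, Hyperbolic geometry and homeomorphisms, \emph{Geometric topology (Athens, Ga., 1977)}, Academic Press, 1979, 543--555.

\bibitem{TV1} P. Tukia and J. V\"ais\"al\"a, Lipschitz and quasiconformal approximation and extension, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 6 (1981), 303--342.

\bibitem{TV2} P. Tukia and J. V\"ais\"al\"a, Quasiconformal extension from dimension $n$ to $n+1$, \emph{Ann. of Math.} 115 (1982), 331--348.

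\bibitem{V} J. V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. 229, Springer, 1971.

\end{thebibliography}

\end{document}
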